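\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
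\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title{On Degenerations of Fano Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We show that the special fibre of a degeneration of a smooth Fano variety over a discrete valuation ring of characteristic $p>0$ always contains a geometrically irreducible subvariety.
This extends a theorem of Koll\'ar (2007) to positive characteristic, with no assumption on the residue field.
We also show that, in every dimension and every positive characteristic, the log canonical centres of a log canonical Fano pair have a common point.
Both results are obtained by intersecting certain distinguished subvarieties, and the intersections are controlled by a dimension count for degenerating families of arcs.

\section{Introduction}

The absence of rational points can force a variety to break into Galois conjugate pieces.
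This is the decisive step in the count of $[3\times3;3]$-MRD codes by Gluesing-Luerssen \cite[Sec.~5]{GL20}, which follows Menichetti~\cite{Men73}.
The determinant of such a code defines a plane cubic without rational points, so by the Hasse--Weil bound the cubic consists of three conjugate lines, and the code is then recovered from their position.
The Galois group moves every irreducible subvariety of this triangle: any two sides meet, but the three sides have no common point.

The triangle is a degeneration of curves with trivial canonical class.
Koll\'ar~\cite{Ko07} proved that in characteristic zero nothing of this kind happens for Fano varieties: each of their degenerations contains a geometrically irreducible subvariety.
His proof rests on resolution of singularities and on a variant of the Koll\'ar--Shokurov connectedness theorem, which in turn needs Kawamata--Viehweg vanishing.
In the closing remark of~\cite{Ko07} he names these as the obstacles in characteristic~$p$, and suggests that the connectedness theorem may nevertheless be true there.

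We will prove Koll\'ar's theorem for all smooth Fano varieties in characteristic~$p$, and the connectedness theorem for log canonical Fano pairs.
As with the cubic, we decompose the special fibre into conjugate pieces and study how they meet.
We single out a Galois-stable class of closed subsets, called essential, and show that it is closed under intersection.
Its smallest member is the subvariety we are looking for.
The two main results are Theorems~\ref{T-Main} and~\ref{T-Centres}.
In Section~\ref{S-Red} we reduce them to the statement about intersections, Theorem~\ref{T-Inter}.
Section~\ref{S-Arcs} contains the dimension count, and Section~\ref{S-Inter} applies it to the cone over the degeneration.

Several ideas are borrowed.
Intersecting conjugate components is the decomposition-intersection procedure of field arithmetic~\cite{FJ08}.
The interpretation of log discrepancies as codimensions in arc spaces is due to Musta\c{t}\u{a} and Ein--Lazarsfeld--Musta\c{t}\u{a}~\cite{ELM04}, and to Zhu~\cite{Zh13} in characteristic~$p$.
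Our parameter spaces are modelled on Drinfeld's proof of the Grinberg--Kazhdan theorem~\cite{Dr02}, and we let points collide as in the fusion construction of Beilinson and Drinfeld.
Frobenius is used to remove an error term, as in Mori's work~\cite{Mo79}.
The function we minimize is a relative of the weight function of~\cite{MN15}, and Theorem~\ref{T-Arcs} takes the place of the convexity of log discrepancies that Xu and Zhuang~\cite{XZ21} derive from multiplier ideals in characteristic zero.

\section{Preliminaries and Statement of Main Results}

Throughout, $p$ is a prime, and subvarieties are closed and nonempty.

\begin{defi}
A \emph{Fano degeneration} over a discrete valuation ring~$R$ is a proper $R$-scheme whose generic fibre is smooth, geometrically connected, of positive dimension, and has ample anticanonical bundle.
\end{defi}

We need some terminology for varieties over an algebraically closed field.
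A \emph{divisorial valuation} is one of the form $w=\lambda\ord_E$, where $\lambda\in\Q_{>0}$ and $E$ is a prime divisor on a normal birational model.
An \emph{$\ell$-form} is a nonzero rational section~$\omega$ of the $\ell$-th power of the canonical bundle, and we put
\[
   A_\omega(w)=\lambda\big(1+\ord_E(\omega)/\ell\big).
\]
A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier.
Its \emph{log discrepancy} is $a(w)=A_\theta(w)$, where $\theta$ is an $\ell$-form with $\dv\theta=-\ell\Delta$ near the centre of~$w$.
The pair is \emph{log canonical} if $a(w)\geq0$ for all~$w$ with centre on~$X$.
The centres of the valuations with $a(w)=0$ are then the \emph{log canonical centres}.

The earlier results closest to ours are the following.

\begin{rem}
\begin{itemize}
\item[(a)] In residue characteristic zero, geometrically irreducible subvarieties exist in degenerations of Fano varieties by \cite[Thm.~3]{Ko07}, and in degenerations of rationally connected varieties by Hogadi and Xu~\cite{HX09}.
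\item[(b)] Starr~\cite{St06} obtains them in any characteristic under two hypotheses: the generic fibre is separably rationally connected, and the residue field contains an algebraically closed field.
\item[(c)] Over finite residue fields, rational points on degenerations are provided by point-counting congruences \cite{FR05,EX09}.
\item[(d)] The connectedness theorem \cite[Thm.~17.4]{Ko92} has been extended to threefolds in characteristic $p>5$ through the minimal model program; see \cite{NT20,FW24}. We know of no such result for general pairs of higher dimension.
\end{itemize}
\end{rem}

Our first result needs neither of the hypotheses in~(b).

\begin{theo}\label{T-Main}
Let $R$ be a discrete valuation ring of characteristic~$p$ with residue field~$k$.
The special fibre of every Fano degeneration over~$R$ contains a geometrically irreducible $k$-subvariety.
In particular, it has a $k$-point if $k$ is perfect and pseudo algebraically closed.
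\end{theo}

The triangle shows that ampleness of the anticanonical bundle cannot be replaced by triviality.

\begin{theo}\label{T-Centres}
Let $(X,\Delta)$ be a projective log canonical pair over an algebraically closed field of characteristic~$p$, with $-(K_X+\Delta)$ ample.
Then there is a point of~$X$ that lies on all log canonical centres.
In particular, the union of these centres is connected.
\end{theo}

Both theorems will be derived in the following setting.

\begin{nota}\label{N-Set}
Let $k$ be algebraically closed of characteristic~$p$.
Let $C$ be a smooth affine curve and $\pi$ a regular function on~$C$ whose only zero is a simple zero at~$c$.
Let $(\cX,\Delta)$ be a pair with $-(K_\cX+\Delta)$ ample, and $\cX\to C$ a projective morphism whose generic fibre is geometrically irreducible of dimension $n\geq1$.
Denote by~$\cV$ the set of divisorial valuations~$v$ with centre on~$\cX$ and $v(\pi)=1$.
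We assume that
\[
   \mu:=\inf\{a(v)\mid v\in\cV\}>-\infty .
\]
\end{nota}

For a closed set $F\subseteq\cX$ let $v(I_F)$ be the least value of~$v$ on the stalk of the ideal sheaf~$I_F$ at the centre of~$v$.
It is positive iff the centre lies in~$F$.

\begin{defi}
A closed subset $F$ of the fibre $\cX_c$ is \emph{essential} if there is $\alpha>0$ such that
\[
   \inf\{a(v)\mid v\in\cV,\ v(I_F)\geq\alpha\}=\mu .
\]
\end{defi}

We do not assume that the infimum is attained.
Note that an essential set is nonempty.

\begin{theo}\label{T-Inter}
In the setting of Notation~\ref{N-Set}, the intersection of two essential sets is essential.
\end{theo}

\section{Reduction Step: Proof of Theorems~\ref{T-Main} and~\ref{T-Centres}}\label{S-Red}

In this section we assume Theorem~\ref{T-Inter}.

\begin{prop}\label{P-Min}
There is an essential set contained in all others, and it is irreducible.
\end{prop}

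\begin{proof}
The fibre $\cX_c$ is essential, because a power of its radical ideal lies in~$(\pi)$.
By Theorem~\ref{T-Inter} and Noetherianity there is a smallest essential set~$F$.
Suppose $F=F'\cup F''$ with $F',F''$ closed.
Then $I_{F'}I_{F''}\subseteq I_F$, so $v(I_F)\geq\alpha$ implies $v(I_{F'})\geq\alpha/2$ or $v(I_{F''})\geq\alpha/2$.
Hence one of $F',F''$ is essential and thus equal to~$F$.
\end{proof}

Next we bring a Fano degeneration into the shape of Notation~\ref{N-Set}.
We will use the following fact twice.
Over $k[[\pi]]$, or over the germ of a smooth curve, every proper model of a smooth Fano variety~$X$ is dominated by a normal flat projective model with an ample line bundle~$\cL$ such that $\cL|_X\cong\cO_X(-\ell K_X)$ for some $\ell>0$.
Indeed, take the closure of~$X$ in a plurianticanonical embedding.
By \cite[Cor.~5.7.12]{RG71} some blow-up of this closure with centre in the special fibre dominates the given model.
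Its normalization has the required properties.

\medskip
\noindent{\it Proof of Theorem~\ref{T-Main}.}
The image of a geometrically irreducible subvariety under a proper morphism is geometrically irreducible, so we may always pass to a dominating model.
A purely inseparable extension of~$k$ does not affect the assertion either.
Hence we may assume that $R=k[[\pi]]$ with $k$ perfect, and that the degeneration is flat and projective.

It is then given by an $R$-point of a Hilbert scheme over~$k$.
By Greenberg's theorem~\cite{Gr66} this point can be approximated to any order by a point over the henselization of $k[\pi]_{(\pi)}$.
A close approximation has the same special fibre, and its generic fibre is still smooth, geometrically connected and Fano, since these are open conditions.
So we may assume that the degeneration $\cX$ is defined over a smooth affine $k$-curve~$C$ with a $k$-point~$c$.
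We may also assume that $\cX$ is normal and carries a bundle~$\cL$ as above.

Shrink $C$ so that $c$ is the only zero of~$\pi$, that $\cX\setminus\cX_c$ is smooth, and that $\ell K_\cX+\cL$ is linearly equivalent to a divisor supported on~$\cX_c$.
After subtracting a multiple of $\dv\pi$, this divisor has the form $-\ell\Delta$ with $\Delta\geq0$.
Then $-(K_\cX+\Delta)$ is ample.
Now extend scalars to~$\bar k$.

We check that $\mu>-\infty$.
Cover $\cX$ by finitely many affine open sets~$U$ carrying an $\ell$-form~$\theta$ with divisor $-\ell\Delta$.
Since $\theta$ is regular on the smooth variety $U\setminus\cX_c$, the form $\pi^h\theta$ comes from a section of $(\bigwedge^{n+1}\Omega_U)^{\otimes\ell}$ for some~$h$.
It therefore has no poles on any normal model over~$U$.
This gives $a(v)\geq-h/\ell$ for all $v\in\cV$ with centre in~$U$.

Thus we are in the setting of Notation~\ref{N-Set}.
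The group $\mathrm{Gal}(\bar k/k)$ acts on~$\cV$ and preserves log discrepancies, so it permutes the essential sets.
The smallest one is invariant, and irreducible by Proposition~\ref{P-Min}.
It descends to a geometrically irreducible $k$-subvariety of the special fibre.
If $k$ is perfect, this subvariety with its reduced structure is geometrically integral, which gives the last assertion.
\hfill$\square$

\medskip
The next lemma is needed both for Theorem~\ref{T-Centres} and in Section~\ref{S-Inter}.

\begin{lemma}\label{L-Prod}
Let $\theta$ be an $\ell$-form on a variety~$Y$, let $b\in\mathbb Z$, and consider $\omega=x^b\,\theta\otimes(dx/x)^{\ell}$ on $Y\times\A^1$.
Let $w$ be a divisorial valuation of $k(Y)(x)$ with $w(x)\geq0$.
Then its restriction~$v$ to $k(Y)$ is trivial or divisorial, and
\[
   A_\omega(w)\geq A_\theta(v)+b\,w(x)/\ell ,
\]
where $A_\theta(v)=0$ if $v$ is trivial.
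\end{lemma}

\begin{proof}
The first assertion is the classical one that restrictions of Abhyankar valuations are Abhyankar.
Change the model so that $Y$ is smooth and affine, $v$ is a multiple of $\ord_E$ for a smooth divisor $E=\dv e$, and $\dv\theta$ is supported on~$E$.
If $v$ is trivial, take $E$ empty.
Then $w$ has a centre on $Y\times\A^1$, and $\omega$ is $e^{\ell A_\theta(\ord_E)}x^b$ times the $\ell$-th power of a logarithmic volume form along $\{ex=0\}$, up to a unit.
A logarithmic volume form has at most a simple pole along every divisor over $Y\times\A^1$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{T-Centres}.}
We may assume that there is a log canonical centre.
Consider $\cX=X\times\A^1$ with boundary $\Delta\times\A^1+X\times\{0\}$, and let $\pi$ be the coordinate on~$\A^1$.
Lemma~\ref{L-Prod} with $b=0$ gives $a(v)\geq0$ on~$\cV$.
Let $F$ be the centre of a divisor~$E$ over~$X$ with log discrepancy~$0$.
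Blowing up $E\times\{0\}$ yields $v\in\cV$ with $a(v)=0$ and $v(I_{F\times\{0\}})\geq1$.
Hence $\mu=0$ and $F\times\{0\}$ is essential.
The set of Proposition~\ref{P-Min} thus lies in all log canonical centres.
\hfill$\square$

\section{Degenerating Families of Arcs}\label{S-Arcs}

From now on $k$ is algebraically closed of characteristic~$p$.
We study a family of curves mapping to an affine variety~$V$, with prescribed contact at several points that collide in the limit.
We show that the limit gives valuations whose total log discrepancy is at most that of the prescribed contacts, up to an arbitrarily small error.

\begin{nota}\label{N-V}
Let $V=\Spec\cO$ be a normal affine variety of dimension~$N$, let $0\neq\pi\in\cO$, and let $\omega$ be an $\ell$-form with $\dv\omega\leq0$.
Choose a Noether normalization $y=(y_1,\ldots,y_N)$ such that $k(V)$ is separable of degree at least~$2$ over~$k(y)$.
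Since $\omega$ has no zeros,
\[
   J:=(dy_1\wedge\dots\wedge dy_N)^{\ell}/\omega\in\cO .
\]
Choose a primitive element $z\in\cO$ with minimal polynomial $\Phi(y,z)$, and put $D=\partial\Phi/\partial z$.
Then $D\neq0$, and $D\cO\subseteq k[y,z]$ by the usual property of the different.
Multiplying $z$ by a nonzero element of $k[y]\cap\pi J\cO$, we arrange that $\pi J$ divides $D$ in~$\cO$.
\end{nota}

We use Mumford's local intersection numbers on a normal surface germ~\cite{Mu61}.
They are defined for Weil divisors without common components, are rational and bilinear, are nonnegative on effective divisors, and are the usual numbers if one divisor is Cartier.

\begin{defi}\label{D-Test}
A \emph{test surface} consists of the following data.
\begin{itemize}
\item[(a)] A normal quasi-projective surface~$T$ with a point~$o$, and a function~$\varepsilon$ that vanishes at~$o$ and is smooth on $T\setminus\{o\}$.
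The curve $T_0=\{\varepsilon=0\}$ is then reduced, and we denote its branches at~$o$ by~$B_i$.
\item[(b)] A morphism $\sigma:T\to V$ such that $\sigma^*\pi$ vanishes at~$o$ and $\sigma^*D$ is not identically zero on any~$B_i$.
Put $\Pi=\dv\sigma^*\pi$.
\item[(c)] A $\Q$-divisor~$W$ and finitely many pairs $(g,G)$, where $g\in\cO$ and $G$ is an effective $\Q$-divisor.
The divisors $W$ and $G$ are supported on~$\Pi$.
\item[(d)] A smooth quasi-projective scheme~$\cY$ over $T\setminus\{o\}$ of pure relative dimension~$N$, and a morphism $f:\cY\to V$ such that $\cY\to V\times T$ is generically \'etale.
\end{itemize}
We require that $\sigma$ lifts to a section of~$\cY$ near every point of $T\setminus\{o\}$, and that on~$\cY$
\begin{equation}\label{e-Test}
   \dv f^*\pi=\Pi,\qquad \dv f^*g\geq G\ \text{ for all pairs }(g,G),\qquad \dv f^*\omega\leq\ell W .
\end{equation}
Here $f^*\omega$ is taken relative to~$T$, and divisors on~$T$ are pulled back to~$\cY$.
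\end{defi}

\begin{theo}\label{T-Arcs}
Given a test surface and $\eta>0$, there are divisorial valuations~$w_i$ with centres on~$V$, one for each branch~$B_i$, such that
\[
   w_i(\pi)=\Pi\cdot B_i,\qquad w_i(g)\geq G\cdot B_i\ \text{ for all pairs }(g,G),\qquad
   \sum_iA_\omega(w_i)\leq W\cdot T_0+\eta .
\]
\end{theo}

The proof occupies the rest of the section.
We begin with three consequences of Hensel's lemma; the third is the change of variables lemma of \cite[Lem.~3.4]{DL99}.

\begin{lemma}\label{L-Hensel}
Let $\kappa\geq3$, and let $\F\supseteq k$ be algebraically closed.
\begin{itemize}
\item[(a)] Let $A$ be a complete local $k$-algebra and $(y,z)\in A^{N+1}$.
Suppose that $\fd=D(y,z)A$ is a proper invertible ideal and $\Phi(y,z)\in\fd^\kappa$.
Then $\Phi(y,z')=0$ for some $z'\equiv z\bmod\fd^{\kappa-1}$.
If $A$ is a normal domain, $(y,z')$ defines a homomorphism $\cO\to A$.
\item[(b)] Let $\alpha,\alpha':\cO\to\F[[\tau]]$ be homomorphisms and $e=\ord\alpha(D)$, with $0<e<\infty$.
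If they agree on $y$ and~$z$ modulo $\tau^{(\kappa-1)e}$, then they agree on~$\cO$ modulo $\tau^{(\kappa-2)e}$.
\item[(c)] Let $Y$ be smooth of finite type and relative dimension~$N$ over $\F[[\tau]]$, let $\psi:Y\to\A^N_{\F[[\tau]]}$ be a morphism, and let $m>2\iota$.
On the set of sections modulo~$\tau^m$ along which the Jacobian determinant has order~$\iota$, the nonempty fibres of~$\psi$ have dimension~$\iota$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Substitute $z'=z+D^{\kappa-1}\xi$, divide by~$D^\kappa$, and solve for~$\xi$ by Hensel's lemma.
The resulting map on $k[y,z]$ extends to $\cO[1/D]$, and the image of~$\cO$ is integral over~$A$.

(b) For $g\in\cO$ the two values of $Dg\in k[y,z]$ agree modulo $\tau^{(\kappa-1)e}$, and so do those of~$D$.

(c) Fix a lift $b\in\F[[\tau]]^N$ of the image point.
By Newton's method every member of the fibre is congruent modulo $\tau^{m-\iota}$ to an exact preimage of~$b$ with nonzero Jacobian determinant, and there are finitely many of those.
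Within such a congruence class, membership in the fibre is the linear condition that the displacement lies in the kernel of the Jacobian matrix modulo~$\tau^m$.
This kernel has dimension~$\iota$.
\end{proof}

Now fix a test surface.
After an \'etale base change of $(\A^1,0)$ and shrinking~$T$, we may regard~$\varepsilon$ as a morphism to a smooth pointed curve $(S,0)$ such that $\Pi$ is finite over~$S$ and meets~$T_0$ only in~$o$.
Then $W\cdot T_s=W\cdot T_0$ for all fibres~$T_s$, and likewise for~$\Pi$.
Fix an integer $\kappa\geq4$ with
\begin{equation}\label{e-kappa}
   G\leq(\kappa-2)\Pi\ \text{ for all pairs }(g,G),\qquad 2W\leq(\kappa-3)\Pi .
\end{equation}

For $d\geq1$ let $\cM_d$ be the space of all $m=(s,\fd,y,z)$, where $s\in S$, $\fd\subseteq\cO_{T_s}$ is an invertible ideal of colength~$d$, and
\[
   y\in(\cO_{T_s}/\fd^\kappa)^N,\quad z\in\cO_{T_s}/\fd^{\kappa-1},\quad
   D(y,z)\text{ generates }\fd/\fd^{\kappa-1},\quad \Phi(y,z)\equiv0\bmod\fd^\kappa .
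\]
The last condition does not depend on the representative of~$z$.
The space $\cM_d$ is a locally closed subscheme of a vector bundle over an open part of the relative Hilbert scheme of points, hence of finite type.

Consider a branch of~$T_s$, with parameter~$\tau$, at a point of the support of~$\fd$.
An arc $\alpha:\cO\to\F[[\tau]]$ \emph{represents}~$m$ on this branch if it agrees with $(y,z)$ modulo $\fd^{\kappa-1}$.
Such arcs exist by Lemma~\ref{L-Hensel}(a), and by~(b) any two agree modulo $\fd^{\kappa-2}$.
In particular the orders of $\pi$ and~$J$, which divide~$D$, depend only on~$m$ and the branch.
Let $\nu(m)$ be the sum of the orders of~$J$ over all these branches.

Let $\cN_d$ be the space of all $(s,\fd,\beta)$ with $s\neq0$ and $\fd$ as before, where $\beta$ is a section of~$\cY$ over $\Spec\cO_{T_s}/\fd^\kappa$ such that $\beta^*f^*D$ generates $\fd/\fd^\kappa$, and where the support of~$\fd$ contains $\Pi\cap T_s$.
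Composition with~$f$ gives a morphism $\cN_d\to\cM_d$.
We call the points of its image \emph{good}.
If $m$ is good, a lift of~$\beta$ gives a representing arc at each point~$P$ of the support.
Hence by \eqref{e-Test} and~\eqref{e-kappa} every representing arc~$\alpha$ at~$P$ satisfies
\begin{equation}\label{e-Good}
   \ord\alpha(\pi)=(\Pi\cdot T_s)_P,\qquad \ord\alpha(g)\geq(G\cdot T_s)_P .
\end{equation}

\begin{prop}\label{P-Lower}
Let $\cG\subseteq\cM_d$ be the closure of the image of an irreducible component of~$\cN_d$, and let $\nu$ be the generic value of $\nu(m)$ on~$\cG$. Then
\[
   \dim\cG\geq1+\kappa dN-W\cdot T_0-\nu/\ell .
\]
\end{prop}

\begin{proof}
The fibres $T_s$ with $s\neq0$ are smooth, so the pairs $(s,\fd)$ form a smooth scheme of dimension $1+d$.
Over it the sections~$\beta$ form a Weil restriction of~$\cY$, which is smooth of relative dimension $\kappa dN$.
The condition $\beta^*f^*D\in\fd$ is given by $d$ equations, and generating~$\fd$ is then an open condition.
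So is the condition on the support.
Indeed, over a complete local base, $\beta$ lifts to the formal neighbourhood of~$\fd$, where $\fd$ is generated by the pullback of~$D$ and is therefore divisible by the equation of~$\Pi$.
As $\Pi$ is finite over~$S$, the condition passes from the closed point to the whole base.
Hence all components of~$\cN_d$ have dimension at least $1+\kappa dN$.

It remains to bound the fibre over a good point~$m$.
Let $P$ be a point of multiplicity~$e$ in~$\fd$, and $\iota_P$ the order of the Jacobian determinant of $y\circ f$ along a lift of~$\beta$ at~$P$.
Since $f^*(dy_1\wedge\dots\wedge dy_N)^\ell=f^*J\cdot f^*\omega$, we get from \eqref{e-Test}
\[
   \iota_P\leq\ord_P(J)/\ell+(W\cdot T_s)_P .
\]
Both $\ord_P(J)$ and $(\Pi\cdot T_s)_P$ are at most~$e$, so $2\iota_P<\kappa e$ by~\eqref{e-kappa}.
By Lemma~\ref{L-Hensel}(c) the fibre has dimension at most $\nu(m)/\ell+W\cdot T_s$.
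\end{proof}

For some~$d$ the closure of the set of good points meets $\{s=0\}$.
To see this, let $\fd$ be the ideal generated by $\sigma^*D$ in $\hat\cO_{T,o}$.
It is finite and flat over $\hat\cO_{S,0}$, and together with~$\sigma$ it defines an $\hat\cO_{S,0}$-point of some~$\cM_d$.
Its generic point is good, because $\sigma$ lifts locally to~$\cY$.
From now on let $d$ be \emph{minimal} with this property, and choose $\cG$ as in Proposition~\ref{P-Lower} meeting $\{s=0\}$.

\begin{prop}\label{P-Limit}
Let $m$ be a geometric point of~$\cG$ with $s=0$.
Then $\fd$ is supported at~$o$, and arcs~$\alpha_i$ representing~$m$ on the branches~$B_i$ satisfy
\[
   \ord\alpha_i(\pi)=\Pi\cdot B_i,\qquad \ord\alpha_i(g)\geq G\cdot B_i,\qquad \sum_i\ord\alpha_i(J)=\nu .
\]
\end{prop}

\begin{proof}
Extending~$k$, we may assume that $m$ is a $k$-point.
Choose a $k[[s']]$-point of~$\cG$ with closed point~$m$ whose generic point is good and has the generic value~$\nu$.
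Its divisor splits into the part specializing to~$o$ and a remainder.
All points of~$\Pi$ specialize to~$o$, so the first part is nonempty and its generic point is again good.
By minimality of~$d$ there is no remainder.

Let $A$ be the completed local ring of $T\times_S\Spec k[[s']]$ at~$o$.
It is Cohen--Macaulay and regular away from the closed point, hence a normal domain.
By Lemma~\ref{L-Hensel}(a) our family lifts to a homomorphism $\cO\to A$.
This induces arcs representing both~$m$ and the generic point of the family, and by~\eqref{e-kappa} it suffices to treat these arcs.
The rings $A/\pi A$ and $A/JA$ are finite and flat over $k[[s']]$, because $\pi$ and~$J$ divide~$D$.
Comparing their generic and special fibres, and using~\eqref{e-Good}, we obtain
\begin{equation}\label{e-Sums}
   \sum_i\ord\alpha_i(\pi)=\Pi\cdot T_0,\qquad \sum_i\ord\alpha_i(J)=\nu .
\end{equation}

By~\eqref{e-Good} the image of~$g$ in~$A$ is zero or has divisor at least the pullback of~$G$.
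The ring $A$ is free of some rank~$r$ over $\hat\cO_{T,o}$.
The norm of~$g$ is thus zero or has divisor at least~$rG$, and on~$T_0$ it restricts to the $r$-th power of the restriction of~$g$.
Hence $\ord\alpha_i(g)\geq G\cdot B_i$.
The same argument gives $\ord\alpha_i(\pi)\geq\Pi\cdot B_i$, and equality follows from~\eqref{e-Sums}.
\end{proof}

The last ingredient converts codimensions into log discrepancies.
Recall that a cylinder in the arc space of~$\A^N$ is the preimage of a constructible set of jets.
We use the following result from~\cite{Zh13}: the order of vanishing along the generic arc of an irreducible cylinder is a divisorial valuation, unless it is trivial.

\begin{lemma}\label{L-Codim}
Let $\alpha:\cO\to\F[[\tau]]$ be an arc such that $\alpha(y)$ is the generic point of an irreducible cylinder of codimension~$\gamma$, and $\ord\alpha(\pi)>0$.
Then $w=\ord\circ\,\alpha$ is a divisorial valuation of $k(V)$, and $A_\omega(w)+w(J)/\ell\leq\gamma$.
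\end{lemma}

\begin{proof}
The map $\alpha$ is injective on~$k[y]$, hence on~$\cO$.
The valuation~$w$ is nontrivial and extends the divisorial valuation of the cylinder to a finite extension of~$k(y)$.
So $w=\lambda\ord_E$ with $\lambda$ a positive integer.
We may take $E$ to be a smooth divisor on a smooth model $Y\to V$ on which the divisor of $dy_1\wedge\dots\wedge dy_N$ equals~$bE$.
The arc~$\alpha$ lifts to~$Y$ and has contact~$\lambda$ with~$E$.
Jets with this contact have codimension~$\lambda$, so at a high level their image in the jets of~$\A^N$ has codimension $\lambda+\lambda b$ by Lemma~\ref{L-Hensel}(c).
This image contains the generic point of the cylinder.
Thus $\gamma\geq\lambda(1+b)=A_\omega(w)+w(J)/\ell$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{T-Arcs}.}
Let $\cB$ be an irreducible component of $\cG\cap\{s=0\}$.
Then $\dim\cB=\dim\cG-1$.
Let $O=\hat\cO_{T_0,o}$, let $\tilde O=\prod_ik[[\tau_i]]$ be its normalization, and put $\delta=\dim_k\tilde O/O$.
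For large~$h$ the ideal $\fn=\prod_i\tau_i^hk[[\tau_i]]$ is contained in $\fd^\kappa$ for all invertible $\fd\subseteq O$ of colength~$d$.

Let $\tilde\cB$ be the space of pairs $(m,\tilde y)$, where $m\in\cB$ and $\tilde y\in(O/\fn)^N$ lifts the entry~$y$ of~$m$.
It is an affine bundle over~$\cB$ of rank $N(\dim_kO/\fn-\kappa d)$.
The projection to~$\tilde y$ has finite fibres.
Indeed, fix a lift of~$\tilde y$ to~$O^N$.
By Lemma~\ref{L-Hensel}(a) every possible~$m$ comes from one of the finitely many roots of $\Phi(\tilde y,\cdot)$ in~$O$, and the root determines $\fd$ and~$z$.
By Proposition~\ref{P-Lower} the image of~$\tilde\cB$ in $(\tilde O/\fn)^N$ therefore has codimension
\[
   N\delta+\kappa dN-\dim\cB\leq N\delta+W\cdot T_0+\nu/\ell .
\]
The same bound holds for $\sum_i\gamma_i$, where $\gamma_i$ is the codimension of its projection to the factor $(k[\tau_i]/\tau_i^h)^N$.

Take the generic point of~$\tilde\cB$, and extend the $i$-th component of~$\tilde y$ to a vector of power series by independent transcendental coefficients.
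By Lemma~\ref{L-Hensel}(a) this vector is the $y$-part of an arc~$\alpha_i$ representing the generic point of~$\cB$ on~$B_i$.
Put $w_i=\ord\circ\,\alpha_i$.
Proposition~\ref{P-Limit} gives the first two assertions of the theorem, as well as $\sum_iw_i(J)=\nu$.
By Lemma~\ref{L-Codim} the $w_i$ are divisorial and
\begin{equation}\label{e-delta}
   \sum_iA_\omega(w_i)\leq\sum_i\gamma_i-\nu/\ell\leq W\cdot T_0+N\delta .
\end{equation}

It remains to replace $N\delta$ by~$\eta$.
Return to the original test surface.
For a power~$q$ of~$p$ let $T'\to T$ be the $k$-linear Frobenius morphism with $\cO_{T'}=\cO_T^{1/q}$, and put $\varepsilon'=\varepsilon^{1/q}$.
The pair $(T',\varepsilon')$ is the twist of $(T,\varepsilon)$ by an automorphism of~$k$, so it has the same branches and the same~$\delta$.
Pulling back $\sigma$, $\cY$, $W$ and all~$G$ makes $T'$ a test surface, and the numbers $\Pi\cdot B_i$, $G\cdot B_i$, $W\cdot T_0$ are multiplied by~$q$.
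Apply~\eqref{e-delta} to~$T'$ and divide the valuations by~$q$.
The error term becomes $N\delta/q$, which is less than~$\eta$ for large~$q$.
\hfill$\square$

\section{Intersections of Essential Sets: Proof of Theorem~\ref{T-Inter}}\label{S-Inter}

We return to Notation~\ref{N-Set} and first describe the variety~$V$.
Choose~$\ell$ such that $\cL=\cO_\cX(-\ell(K_\cX+\Delta))$ is very ample and the ring $\cO=\bigoplus_{m\geq0}\cO_m$, where $\cO_m=H^0(\cX,\cL^m)$, is generated by~$\cO_1$ over~$\cO_0$.
Then $V=\Spec\cO$ is normal of dimension $N=n+2$.
Fix a finite set of generators~$x$ of~$\cO_1$ and put $U_x=\{x\neq0\}\subseteq\cX$.
The section $x^{-1}$ of~$\cL^{-1}$ is an $\ell$-form~$\theta_x$ with divisor $-\ell\Delta$ on~$U_x$.
The forms $x\,\theta_x\otimes(dx/x)^\ell$ on the open sets $U_x\times\Gm\subseteq V$ glue to an $\ell$-form~$\omega$.
These sets cover~$V$ up to codimension $n+1\geq2$, so $\dv\omega\leq0$.
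Fix $D$ as in Notation~\ref{N-V}.

Let $w$ be a divisorial valuation with centre on~$V$ and $w(\pi)>0$.
Denote by~$\bar w$ its restriction to $k(\cX)$, and put $w(\cO_1)=\min_xw(x)$.
If $x$ attains this minimum, then $\bar w$ has its centre in~$U_x$, and Lemma~\ref{L-Prod} gives
\begin{equation}\label{e-Cone}
   A_\omega(w)\geq a(\bar w)+w(\cO_1)/\ell .
\end{equation}
The positive sign of the last term is the consequence of ampleness that drives the proof.

Let $F_1,F_2$ be essential, with a common constant~$\alpha$.
Choose~$m$ and finite sets $\cA_j\subseteq\cO_m$ generating $I_{F_j}\otimes\cL^m$.
Let $\eta>0$ and choose $v_1,v_2\in\cV$ with
\[
   a(v_j)\leq\mu+\eta,\qquad v_j(I_{F_j})\geq\alpha .
\]
Write $v_j=\ord_{E_j}/b_j$, where $b_j=\ord_{E_j}\pi$.
We may take $E_j=\dv e_j$ on a smooth affine variety~$Y_j$ with a birational morphism to some~$U_x$, in such a way that $de_j$ vanishes nowhere, $Y_j\setminus E_j$ is an open subset of~$\cX$, and $\dv\pi$ and $\dv\theta_x$ are supported on~$E_j$.

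Fix an extension to $\overline{k(C)}$ of the valuation at~$c$.
For a finite extension~$L$ of~$k(C)$ we write $\cO_L$ for the valuation ring.
Curves through points of~$E_j$ provide distinct points $P_j\in Y_j(\cO_L)$ over~$C$, for some~$L$, that specialize to~$E_j$.
We choose $P_1$ so that some homogeneous component of~$D$ does not vanish at its generic point.

Since $\cX$ is normal, its singular locus has codimension at least~$2$ in the geometric generic fibre.
Hence there is an irreducible projective curve in this fibre that passes through $P_1,P_2$ and avoids the singular locus.
For $n\geq2$ one obtains it by blowing up the two points and taking a general complete intersection.
Let $Z$ be its normalization, and choose preimages of $P_1,P_2$, which we denote by the same letters.
We enlarge~$L$ whenever necessary, so that $Z$ and the points on it that we name are defined over~$L$.

We will also have to deal with auxiliary points of~$Z$.
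The next lemma gives a uniform bound for their contribution.

\begin{lemma}\label{L-Chart}
There is a constant $c_0\geq\mu$, independent of~$L$, with the following property.
For every $P\in Z(L)$ there are a smooth affine $\cO_L$-scheme~$Y_P$ and a morphism~$f'$ from~$Y_P$ to some~$U_x$ such that $f'$ identifies the generic fibre of~$Y_P$ with an open subset of $\cX\times_k\Spec L$, the point~$P$ extends to a section of~$Y_P$, and
\[
   \dv f'^*\pi=\dv\pi,\qquad \dv f'^*\theta_x\leq\ell c_0\dv\pi .
\]
On the right-hand sides $\pi$ is regarded as an element of~$\cO_L$.
\end{lemma}

\begin{proof}
Embed each~$U_x$ in an affine space.
The closure of the image of~$Z$ meets the singular locus of~$\cX$ only over finitely many points of~$C$.
By the Nullstellensatz there is thus an integer~$h$, independent of $P$ and~$L$, with the following property.
If $P$ extends to an $\cO_L$-point of~$U_x$, we can split the coordinates as $(u,u')$, with $n+1$ variables~$u$, and find a vector~$\phi$ of equations of~$U_x$, of the same length as~$u'$, such that $\lambda=\det(\partial\phi/\partial u')(P)$ divides~$\pi^h$ in~$\cO_L$.

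Substitute $u=u(P)+\pi^{2h+2}\xi$ and $u'=u'(P)+\pi^{2h+2}\lambda^{-1}\xi'$.
Multiply~$\phi$ by the adjugate of $(\partial\phi/\partial u')(P)$ and divide by $\pi^{2h+2}$.
The new equations have coefficients in~$\cO_L$, and modulo~$\pi$ they express~$\xi'$ linearly in terms of~$\xi$.
A small irreducible affine neighbourhood~$Y_P$ of the section $\xi=\xi'=0$ in their zero scheme is therefore smooth, with \'etale coordinates~$\xi$.
Its generic fibre is open in $U_x\times_k\Spec L$, because $\phi$ defines~$U_x$ near the generic point of~$P$.
The substitution is constant modulo~$\pi^2$, so $f'^*\pi$ is a unit times~$\pi$ after shrinking.
Finally $(du_1\wedge\dots\wedge du_{n+1})^\ell/\theta_x$ is regular on~$U_x$.
Hence every $c_0\geq(2h+2)(n+1)$ satisfies the last inequality.
\end{proof}

Choose a rational section~$\zeta$ of $\cL^{-1}|_Z$.
Let $\Sigma$ be a reduced divisor on~$Z$, of degree~$r$ greater than twice the genus, which avoids $P_1,P_2$ and contains all other zeros and poles of~$\zeta$.
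For every $b\geq1$ the linear system $|bP_1+\Sigma-bP_2|$ has degree~$r$ and is thus free of base points.
So there is a function~$\varphi$ on~$Z$ with
\[
   \text{divisor of zeros }\ bP_1+\Sigma,\qquad \text{divisor of poles }\ bP_2+\Sigma',\qquad \deg\Sigma'=r,
\]
where $\Sigma'$ avoids $P_1$, $P_2$ and~$\Sigma$.
Fix~$b$ so large that
\begin{equation}\label{e-b}
   (c_0-\mu+1)\,r/(b+r)\leq\eta .
\end{equation}

Let $C'$ be a smooth affine curve with function field~$L$ and a point with local ring~$\cO_L$, and let $t$ be a uniformizer at this point.
We shrink $C'$ around the point as needed.
Consider the smooth surface $T_1=\{t_1t_2=t\}\subseteq C'\times\A^2$.
For $M\geq1$ let $T$ be the normalization of~$T_1$ in the field $L(Z)(t_1)$ defined by
\[
   \varphi=(t_1/t_2)^M,\quad\text{that is,}\quad t_1^{2M}=t^M\varphi .
\]
This equation is irreducible by Eisenstein's criterion, since $\varphi$ has a simple zero.
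The morphism $T\to T_1$ is finite of degree $b+r$.

The generic fibre of $T\to C'$ maps to the complement of the zeros and poles of~$\varphi$ in~$Z$.
There $\zeta$ defines a map to the smooth locus of~$V$.
After multiplying $\zeta$ by a high power of~$\pi$, the pullbacks of all generators~$x$ are regular along $\{t=0\}$.
As $T$ is normal, we obtain a morphism $\sigma:T\to V$ which maps $\{t\neq0\}$ to the smooth locus.
By the choice of~$P_1$, we have $\sigma^*D\neq0$ after multiplying $\zeta$ by a general constant.
Put
\[
   \Pi=\dv\sigma^*\pi=\ord_t(\pi)\,(\dv t_1+\dv t_2),\qquad
   \Theta=\sum_{\Gamma\subseteq\Pi}\min_x\ord_\Gamma(\sigma^*x)\,\Gamma ,
\]
where $\Gamma$ runs over the components of~$\Pi$.

\begin{lemma}\label{L-Comp}
For large~$M$ there is a decomposition $\Pi=\Pi_1+\Pi_2+\Pi'$ into effective divisors without common components such that:
\begin{itemize}
\item[(a)] each component~$\Gamma$ of~$\Pi_j$ lies in $\{t_j=0\}$, and $\Spec\cO_{T,\Gamma}\to\cX$ lifts to~$Y_j$;
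\item[(b)] for each component~$\Gamma$ of~$\Pi'$, this map lifts to~$Y_P$ over~$\cO_L$ for some $P$ in $\Sigma+\Sigma'$;
\item[(c)] if each component is weighted by its degree over the corresponding axis of~$T_1$, then $\Pi'$ makes up the fraction $r/(b+r)$ of~$\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ be an algebraic closure of $k(t_2)((t_1))$, a valued extension of~$L$.
The components~$\Gamma$ over $\{t_1=0\}$ correspond to the conjugacy classes of $\Lambda$-points in the fibre $\varphi^{-1}((t_1/t_2)^M)$.
Counted with multiplicity, the class of~$\Gamma$ has $\ord_\Gamma(t_1)[k(\Gamma):k(t_2)]$ points.
As $M\to\infty$ the value $(t_1/t_2)^M$ tends to~$0$.
By continuity of roots the fibre converges, with multiplicities, to the divisor of zeros of~$\varphi$.
A point close enough to~$P_1$ is an integral point of~$Y_1$, and a point close enough to $P\in\Sigma$ is an integral point of~$Y_P$.
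We assign $\Gamma$ to $\Pi_1$ or~$\Pi'$ accordingly.
The components over $\{t_2=0\}$ are treated in the same way, using the poles.
\end{proof}

\begin{prop}\label{P-Test}
Let $o\in T$ be a point with $t_1=t_2=0$.
A neighbourhood of~$o$, with the morphism~$\sigma$, is a test surface for
\[
   W=a(v_1)\Pi_1+a(v_2)\Pi_2+c_0\Pi'+\Theta/\ell
\]
and the pairs $(x,\Theta)$ for all generators~$x$ and $(g,\,m\Theta+\alpha\Pi_j)$ for $g\in\cA_j$, $j=1,2$.
The function~$\varepsilon$ can be chosen congruent to $t_1-t_2$ modulo $\fm_o\cdot(t_1,t_2)$.
\end{prop}

\begin{proof}
Shrink $T$ so that it is affine, smooth away from~$o$, and contains no other common zero of $t_1,t_2$.
Some finite-dimensional subspace of $\fm_o\cdot(t_1,t_2)$ then generates the $1$-jets at every point other than~$o$.
Add a general element of this subspace to $t_1-t_2$.
The resulting function~$\varepsilon$ has only finitely many critical points besides~$o$, and we remove them.
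No component of its zero set lies in $\{\sigma^*D=0\}$.

We construct~$\cY$ as a disjoint union.
Over $T\setminus\Pi$ we take the product with the smooth locus of $V\setminus\{\pi=0\}$.
Now let $\Gamma$ be a component of~$\Pi$ and $\gamma$ a uniformizer of $\cO_{T,\Gamma}$.
We first define a smooth $\cO_{T,\Gamma}$-scheme~$\cY'$ with a morphism~$f'$ to some~$U_x$.
If $\Gamma\subseteq\Pi'$, let $\cY'$ be the base change of~$Y_P$.
If $\Gamma\subseteq\Pi_j$, put $h=\ord_\Gamma(\Pi)/b_j$ and
\[
   \cY'=\{e_j=\gamma^hu'\}\subseteq Y_j\times\Gm\times\Spec\cO_{T,\Gamma},
\]
where $u'$ is the coordinate on~$\Gm$.
This scheme is smooth since $de_j$ vanishes nowhere, and a local volume form on~$Y_j$ pulls back to $\gamma^h$ times a relative volume form.
Hence
\[
   \dv f'^*\pi=\Pi,\qquad \dv f'^*\theta_x=\ell\,a(v_j)\Pi,\qquad \dv f'^*(g/x^m)\geq\alpha\Pi\ \text{ for }g\in\cA_j .
\]
In both cases $\Spec\cO_{T,\Gamma}\to\cX$ lifts to a section of~$\cY'$ by Lemma~\ref{L-Comp}.

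Map $\cY'\times\Gm$ to $U_x\times\Gm\subseteq V$ by $f'$ and $x=\gamma^{\ord_\Gamma\Theta}u$, where $u$ is the new coordinate.
Then $\sigma$ lifts to a section.
The divisor of the pullback of~$\omega$ is that of $f'^*\theta_x$ plus~$\Theta$, and an element of degree~$m$ acquires the additional divisor~$m\Theta$.
Together with Lemma~\ref{L-Chart} this gives~\eqref{e-Test} over $\cO_{T,\Gamma}$.
We spread the construction out over a neighbourhood of the generic point of~$\Gamma$.
Only finitely many points of~$\Pi$ remain uncovered, and we remove those other than~$o$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{T-Inter}.}
Apply Proposition~\ref{P-Test} and Theorem~\ref{T-Arcs} at each of the finitely many points~$o$ with $t_1=t_2=0$.
Let $i$ run over the branches at all these points, and put
\[
   p_i=\Pi\cdot B_i>0,\qquad p_i'=\Pi'\cdot B_i .
\]
We choose the error terms in Theorem~\ref{T-Arcs} so that their sum is at most $\eta\sum_ip_i$.

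The congruence for~$\varepsilon$ has two consequences.
First, $t_1$ and~$t_2$ have the same order on each~$B_i$, so that
\begin{equation}\label{e-Half}
   \Pi_j\cdot B_i\geq p_i/2-p_i'\qquad(j=1,2).
\end{equation}
Second, on each branch at~$o$ of a component $\Gamma\subseteq\{t_1=0\}$, the functions $\varepsilon$ and~$t_2$ have the same order, and symmetrically.
Thus $\sum_i\Gamma\cdot B_i$ is the degree of~$\Gamma$ over its axis, and Lemma~\ref{L-Comp}(c) yields
\begin{equation}\label{e-Frac}
   \sum_ip_i'=\frac{r}{b+r}\sum_ip_i .
\end{equation}

The valuations~$w_i$ satisfy $w_i(\pi)=p_i$, so $\bar w_i/p_i\in\cV$.
Hence the numbers
\[
   d_i=a(\bar w_i)-\mu p_i,\qquad s_i=w_i(\cO_1)-\Theta\cdot B_i
\]
are nonnegative.
By~\eqref{e-Cone} and the bound on $\sum_iA_\omega(w_i)$,
\[
   \sum_i(d_i+s_i/\ell)\leq2\eta\sum_ip_i+(c_0-\mu)\sum_ip_i' .
\]
With \eqref{e-b} and~\eqref{e-Frac} this gives $\sum_i(d_i+s_i/\ell+p_i')\leq3\eta\sum_ip_i$.
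So there is an index~$i$ with
\[
   d_i+s_i/\ell+p_i'\leq3\eta\,p_i .
\]
Put $v=\bar w_i/p_i$.
Then $a(v)\leq\mu+3\eta$.
Let $x$ be a generator with $w_i(x)=w_i(\cO_1)$.
For $g\in\cA_j$ we get from~\eqref{e-Half}
\[
   \bar w_i(g/x^m)\geq\alpha\,\Pi_j\cdot B_i-ms_i\geq\alpha(p_i/2-p_i')-ms_i .
\]
Therefore $v(I_{F_1}+I_{F_2})\geq\alpha/2-3\eta(\alpha+m\ell)$.
The numbers $\alpha,m,\ell$ do not depend on~$\eta$, so this is at least $\alpha/3$ for all small~$\eta$.
Since a fixed power of $I_{F_1\cap F_2}$ lies in $I_{F_1}+I_{F_2}$, letting $\eta\to0$ shows that $F_1\cap F_2$ is essential.
\hfill$\square$

\section*{Outlook}

Let us record where the hypotheses entered.
Smoothness of the generic fibre served only to set up the pair $(\cX,\Delta)$ and to show $\mu>-\infty$; Theorem~\ref{T-Inter} itself allows singular varieties and boundaries.
Ampleness gave the last term in~\eqref{e-Cone}, and we have no substitute for it on a general rationally connected variety.
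Log canonicity in Theorem~\ref{T-Centres} was needed to make the centres essential, so we do not obtain the connectedness theorem for pairs with worse singularities.
Equal characteristic~$p$ was used twice in Section~\ref{S-Arcs}: the spaces~$\cM_d$ are built from divisors on curves over a field, and the error term $N\delta$ is removed by Frobenius.
Neither step has an evident analogue in mixed characteristic.
This leaves the following question.

\medskip
\noindent\textbf{Open Problem:} Does every degeneration of a separably rationally connected variety, over an arbitrary discrete valuation ring, contain a geometrically irreducible subvariety?

\end{document}
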